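\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Gr}{Gr}

\title[Torsion orders of quartic double solids]{Torsion Orders of Quartic Double Solids and Gushel--Mukai Threefolds}
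\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a very general quartic double solid and a very general Gushel--Mukai threefold have torsion order exactly $6$. It follows that the classical unirational parametrisation of degree $6$ of a very general quartic double solid has the least possible degree, and that neither threefold is stably birational to a quadric bundle over a rational variety. We also show that the integral Hodge conjecture fails at the prime $3$ for the intermediate Jacobian of a very general quartic double solid. The proof attaches an obstruction class to the vanishing cycles of a nodal degeneration, shows that no alteration of the base can kill this class, and evaluates it for the double solid branched along a Kummer surface.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
For a smooth projective rationally connected complex variety $X$, some positive multiple of the diagonal of $X$ admits a decomposition in the sense of Bloch and Srinivas. The least such multiple is the \textit{torsion order} $\Tor(X)$ \cite{CL17}. It is a stable birational invariant, and it divides the degree of every generically finite dominant rational map from a projective space to $X$. Thus it measures how far a unirational variety is from being rational.

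A \textit{quartic double solid} is a double cover of $\PP^3$ branched along a quartic surface. A smooth quartic double solid has a classical unirational parametrisation of degree $6$. Voisin introduced the degeneration method in \cite{Voi15} to prove that the very general one is not stably rational, and her argument shows that its torsion order is even. This leaves the two possibilities $2$ and $6$. The same alternative arises for \textit{Gushel--Mukai threefolds}, the prime Fano threefolds of genus $6$, whose stable irrationality is due to Hassett and Tschinkel \cite{HT19}.

Odd factors of torsion orders have been found for Fano hypersurfaces of larger degree, by means of differential forms or unramified cohomology classes on a degeneration \cite{CL17,Sch21,LS24}. These results do not cover the two families above. Our main result decides the alternative.

\begin{theorem}[See Theorems \ref{thm:qds} and \ref{thm:gm}]\label{thm:intro}
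Let $X$ be a very general quartic double solid or a very general Gushel--Mukai threefold. Then $\Tor(X)=6$.
\end{theorem}

Theorem \ref{thm:intro} is closest to the work of Engel, de Gaay Fortman and Schreieder. They prove in \cite{EGS25a} that a very general cubic threefold has torsion order $2$, by showing that no odd multiple of the minimal class of its intermediate Jacobian is algebraic. In \cite{EGS25b} they detect the prime $3$ on a very general principally polarised abelian sixfold. We take from them the idea of comparing a many-parameter nodal degeneration with the dual graphs of degenerating curves, and the cubical complexes of Section \ref{sec:kummer} are higher-dimensional versions of their Albanese graphs. Their theory concerns vanishing cycles which form a unimodular system. The vanishing cycles that we need do not, and we do not use their results.

We briefly describe the proof. Suppose that a threefold has a set $S$ of nodes which can be smoothed independently. Its vanishing cycles define a diagram $H$ of lattices, indexed by the subsets of $S$. For a prime $\ell$, there is a class $\kappa(H)$ which obstructs splitting off the first homology from the $\FF_\ell$-chains of the corresponding diagram of real tori. If $\ell$ does not divide the torsion order of the very general smoothing, then its third homology is a direct summand, at $\ell$, of the homology of a curve. As dual graphs are one-dimensional, this forces $\kappa(H)$ to vanish on an alteration of the base. We have no control over this alteration, but an argument with perverse sheaves shows that $\kappa(H)$ must then have been zero from the start (Proposition \ref{prop:alteration}). Finally, we show by hand that $\kappa(H)\neq0$ for $\ell=3$ and the sixteen nodes of a Kummer surface.

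\subsection*{Applications}
Firstly, Theorem \ref{thm:intro} restricts the parametrisations and the stable birational models of these threefolds.

\begin{corollary}[See Corollary \ref{cor:applications}]
Let $X$ be as in Theorem \ref{thm:intro}.
\begin{itemize}
\item[i)] The degree of any dominant rational map $\PP^3\dashrightarrow X$ is divisible by $6$. For the quartic double solid, the least degree is exactly $6$.
\item[ii)] $X$ is not stably birational to a quadric bundle of positive relative dimension over a rational variety. In particular, it is not stably birational to a conic bundle over a rational surface, nor to a smooth cubic hypersurface.
\end{itemize}
\end{corollary}

Secondly, the same obstruction applies to the intermediate Jacobian.

\begin{theorem}[See Theorem \ref{thm:qds}]
Let $(J,\theta)$ be the intermediate Jacobian of a very general quartic double solid. If $m\cdot\theta^9/9!$ is the class of an algebraic cycle, then $3$ divides $m$.
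\end{theorem}

Our method detects prime factors of the torsion order, but not their multiplicities. All varieties are over $\CC$, and sheaves on them are taken in the analytic topology.

\section{Torsion orders and curves}

\subsection{Torsion orders}
Our reference for this subsection is \cite{CL17}. Let $X$ be smooth, projective and rationally connected. Let $x_0\in X$ be a closed point, and let $\eta\in X(\CC(X))$ be the generic point.

\begin{definition}
The \textit{torsion order} $\Tor(X)$ is the order of $\eta-x_0$ in $\CH_0(X_{\CC(X)})$.
\end{definition}

Equivalently, it is the least $N>0$ for which there is a rational equivalence
\begin{equation}\label{eq:decomposition}
N\Delta_X=N(X\times x_0)+Z,
\end{equation}
where no component of $Z$ dominates the first factor. In a family over an irreducible base, the very general fibre and the geometric generic fibre have the same torsion order. We also need the specialisation theorem.

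\begin{theorem}\cite{Voi15,CP16,CL17}\label{thm:specialisation}
Consider a flat projective family of threefolds over a smooth connected base, whose general fibre is smooth and rationally connected. If a fibre has at worst nodes, then the torsion order of its resolution divides that of the very general fibre.
\end{theorem}

\subsection{Factorisation through curves}
By a lattice we mean a finitely generated free abelian group.

\begin{definition}\label{def:factor}
A local system of lattices $\VV$ on a smooth connected variety $B^*$ \textit{factors through curves with exponent $m$} if there are a dominant \'etale morphism $V'\to B^*$, finitely many smooth projective families of connected curves $\cC_i\to V'$, and morphisms of local systems
$$\VV|_{V'}\to\bigoplus_i H_1(\cC_i/V',\Z)\to\VV|_{V'}$$
whose composition is multiplication by $m$.
\end{definition}

The proof of part i) below is an argument of Voisin \cite{Voi17}.

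\begin{lemma}\label{lem:factor}
Let $\mathcal X\to B^*$ be a smooth projective family of rationally connected threefolds, with very general fibre $X$. Let $\VV$ be the local system with fibre $H_3(X,\Z)$ modulo torsion.
\begin{itemize}
\item[i)] $\VV$ factors through curves with exponent $\Tor(X)^2$.
\item[ii)] If $m\cdot\theta^{g-1}/(g-1)!$ is algebraic on the $g$-dimensional intermediate Jacobian $(J,\theta)$ of $X$, then $\VV$ factors through curves with exponent $m$.
\end{itemize}
\end{lemma}
\begin{proof}
We work modulo torsion, and identify homology with cohomology by Poincar\'e duality. Let \eqref{eq:decomposition} act on $H^3(X)$, from the second factor to the first. A component of $Z$ whose image in the first factor has dimension $d\leq2$ acts through $H^{2d-3}$ of a resolution of that image. Hence there are a smooth projective surface $D$, possibly disconnected, a morphism $j\colon D\to X$, and a correspondence $z\colon H^3(X)\to H^1(D)$ with $j_*z=N$.

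Write $(j\times j)^*\Delta_X\in\CH_1(D\times D)$ as $\sum n_i[C_i]$, where the $C_i$ are smooth curves mapping to $D\times D$. Let $p_i,q_i\colon H^3(X)\to H^1(C_i)$ be the compositions of $z$ with the two pullbacks. Then
$$N^2\langle\alpha,\beta\rangle=\langle j_*z\alpha,j_*z\beta\rangle=\pm\sum n_i\langle p_i\alpha,q_i\beta\rangle.$$
Therefore $N^2=\pm\sum n_iq_i^\dagger p_i$, where $\dagger$ denotes the adjoint. All of these maps are algebraic correspondences. Carrying out the construction on the geometric generic fibre and spreading out proves i).

For ii), write the given class as $\sum n_if_{i*}[C_i]$ with $f_i\colon C_i\to J$. Evaluating on products of two classes of degree one gives $\sum n_if_{i*}f_{i*}^\dagger=\pm m$ on $H_1(J,\Z)$. We spread out as before.
\end{proof}

\section{Nodal degenerations}\label{sec:degenerations}
In this section we fix a prime $\ell$ and write $\Lambda=\FF_\ell$. Let $B$ be a smooth connected quasi-projective variety of dimension $n$, let $0\in B$, and let $(t_s)_{s\in S}$ be regular functions which vanish at $0$ and have independent differentials there. Let $B^*$ be the locus where no $t_s$ vanishes. We fix a polydisc $\Delta\subset B$ centred at $0$ which has the $t_s$ among its coordinates.

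\subsection{Sheaves on the cube}
Let $Q$ be the poset of subsets of $S$, in which the upward closed sets are declared to be open. A sheaf on $Q$ is a diagram $F$ with maps $F(I)\to F(I')$ for $I\subset I'$. The map
$$p\colon\Delta\to Q,\qquad b\mapsto\{s\in S\mid t_s(b)\neq0\}$$
is continuous. We write $D^b(Q)$ for the derived category of complexes of sheaves of $\Lambda$-modules on $Q$ with finite-dimensional total cohomology.

Let $\Lambda_{\geq I}$ and $\Lambda_{\leq I}$ be the constant sheaves on the supersets and on the subsets of $I$, extended by zero. These are the indecomposable projective and injective objects, respectively. Every object of $D^b(Q)$ has a finite resolution by finite sums of either kind.

By an \textit{alteration} we mean a projective, surjective, generically finite morphism $h\colon\tilde B\to B$ with $\tilde B$ smooth and connected. We write $\tilde\Delta=h^{-1}(\Delta)$ and $\tilde p=p\circ h\colon\tilde\Delta\to Q$. The use of perversity in the next proof is in the spirit of Bhatt's work on absolute integral closures \cite{Bha20}.

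\begin{proposition}\label{prop:alteration}
For any alteration and any $F,G\in D^b(Q)$, the map
$$\Hom_{D^b(Q)}(F,G)\to\Hom_{D(\tilde\Delta,\Lambda)}(\tilde p^*F,\tilde p^*G)$$
is injective.
\end{proposition}
\begin{proof}
Let $j\colon V\to B$ be a dense affine open subset over which $h$ is finite \'etale, and put $\cP=Rj_*(h_*\Lambda|_V)|_\Delta$. The unit $\Lambda\to\cP$ factors through $Rh_*\Lambda$. By the projection formula, it suffices to prove that
\begin{equation}\label{eq:injective}
\Hom(F,G)\to\Hom(p^*F,p^*G\otimes\cP)
\end{equation}
is injective.

\textit{Step 1.} For $I'\subset S$, let $\Delta_{I'}=\{t_s=0\text{ for all }s\notin I'\}$. We claim that
\begin{equation}\label{eq:depth}
H^i_{\Delta_\emptyset}(\Delta_{I'},\cP|_{\Delta_{I'}})=0\quad\text{for }i<|I'|.
\end{equation}
We use standard properties of the perverse t-structure, see \cite[\S4]{BBD82} and \cite[Chapter X]{KS90}. As $j$ is an affine open immersion, $\cP[n]$ is perverse. Restriction to a principal divisor sends ${}^pD^{\geq a}$ to ${}^pD^{\geq a-1}$. Hence $\cP|_{\Delta_{I'}}$ lies in ${}^pD^{\geq n-|S|+|I'|}$, and so does its exceptional pullback to $\Delta_\emptyset$. Since $\Delta_\emptyset$ has dimension $n-|S|$, this pullback has no ordinary cohomology sheaves in degrees below $|I'|$. This proves \eqref{eq:depth}.

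\textit{Step 2.} We identify the intervals $\sigma=[I,I']$ of $Q$ with the faces of the cube $[0,1]^S$. Let $C(\sigma)$ be the complex of global sections of the Godement resolution of $\cP|_{p^{-1}(\sigma)}$. With the restriction maps $C(\sigma)\to C(\sigma')$ for $\sigma'\subset\sigma$, this is a diagram of complexes on the faces. It receives a unit map from the constant diagram $\Lambda$. Consider the total complex
$$T=\bigoplus_\sigma C(\sigma)[\dim\sigma],$$
whose differential combines that of $C(\sigma)$ with the signed restrictions to the facets of $\sigma$.

The faces $[I,I']$ with $|I'|\leq k$ span a subcomplex for each $k$. The graded pieces of this filtration are sums, over $I'$, of the complexes
$$\bigoplus_{I\subset I'}C([I,I'])\big[|I'\setminus I|\big].$$
This is the augmented \v Cech complex of the cover of $\Delta_{I'}\setminus\Delta_\emptyset$ by the sets $\{t_s\neq0\}$, so it computes $R\Gamma_{\Delta_\emptyset}(\Delta_{I'},\cP|_{\Delta_{I'}})[|I'|]$. By \eqref{eq:depth}, it has no cohomology in negative degrees. It follows that $H^0(\Delta_\emptyset,\cP)\to H^0(T)$ is injective. The unit is non-zero in $H^0(\Delta_\emptyset,\cP)$, since it is non-zero in each stalk. Thus there is a chain map $\lambda\colon T\to\Lambda$ which sends the unit of $C([\emptyset,\emptyset])$ to $1$.

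Let $E(\sigma)$ be the cellular cochain complex of the closed face $\sigma$. The components $\lambda_\sigma\colon C^{\dim\sigma}(\sigma)\to\Lambda$ of $\lambda$ define a morphism of diagrams of complexes
$$C\to E,\qquad c\mapsto\big(\sigma'\mapsto\pm\lambda_{\sigma'}(c|_{\sigma'})\big),$$
where the sign depends only on the degree. The unit is sent to a $0$-cocycle on the cube with value $1$ at one vertex, hence at every vertex. So $\Lambda\to C\to E$ is a quasi-isomorphism on each face.

\textit{Step 3.} Replace $F$ by a finite projective resolution and $G$ by a finite injective resolution. The group $\Hom(\Lambda_{\geq I},\Lambda_{\leq I'})$ is $\Lambda$ if $I\subset I'$, and is zero otherwise. The differentials of $\Hom^\bullet(F,G)$ only pass from a face $[I,I']$ to faces contained in it. For any diagram $D$ of complexes on the faces, we may therefore replace each of these copies of $\Lambda$ by $D([I,I'])$, and obtain a complex $\Tot(D)$.

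The map \eqref{eq:injective} is the map on $H^0$ induced by $\Tot(\Lambda)\to\Tot(C)$. By Step 2, its composition with $\Tot(C)\to\Tot(E)$ is a quasi-isomorphism. Hence it is injective.
\end{proof}

\subsection{The obstruction class}
Let $H$ be a sheaf of lattices on a topological space, and write $H_\Lambda=H\otimes\Lambda$. Let
$$\Ch(H)=\Lambda\otimes^{L}_{\Lambda[H]}\Lambda$$
be its complex of group chains, computed by the bar complex. This construction is functorial in $H$ and commutes with pullback. Sending the bar symbol $[x]$ to $x$ defines a natural morphism $\pi\colon\Ch(H)\to H_\Lambda[1]$, which is an isomorphism on first homology.

\begin{definition}
The \textit{obstruction class} $\kappa(H)$ is the morphism $H_\Lambda[1]\to\operatorname{Cone}(\pi)$ in the derived category of sheaves of $\Lambda$-modules.
\end{definition}

Thus $\kappa(H)=0$ if and only if $\pi$ has a section. For local systems, classes of this kind go back to Charlap and Vasquez \cite{CV69}.

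Suppose that $H$ acts freely on a sheaf $Y$ of cell complexes. Then the augmentation $C_*(Y,\Lambda)\to\Lambda$ gives a morphism
\begin{equation}\label{eq:classifying}
C_*(Y/H,\Lambda)\simeq C_*(Y,\Lambda)\otimes^L_{\Lambda[H]}\Lambda\to\Ch(H).
\end{equation}
It is an isomorphism if the stalks of $Y$ are contractible.

Now let $\cC\to\tilde B$ be a family of connected nodal curves. The dual graphs of the fibres form a sheaf of graphs $\Gamma$, in which generisation contracts the edges whose nodes are smoothed.

\begin{lemma}\label{lem:graph}
If $\cC\to\tilde B$ has a section through its smooth locus, then $\kappa(H_1(\Gamma,\Z))=0$.
\end{lemma}
\begin{proof}
Write $H=H_1(\Gamma,\Z)$, and let $v_0$ be the vertex given by the section. We define the universal abelian cover $Y$ of $\Gamma$ as follows. Its vertices are the integral $1$-chains $\gamma$ for which $v_0+\partial\gamma$ is a vertex of $\Gamma$. Each oriented edge $e$ starting at that vertex lifts to an edge from $\gamma$ to $\gamma+e$. This is compatible with contracting edges, so $Y$ is a sheaf of graphs with a free action of $H$ and with quotient $\Gamma$.

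Since $\Gamma$ is one-dimensional, $H_\Lambda[1]$ is a subcomplex of $C_*(\Gamma,\Lambda)$. Composing with \eqref{eq:classifying} and with $\pi$ gives an endomorphism of $H_\Lambda[1]$ which is an isomorphism on stalks. Hence $\pi$ has a section.
\end{proof}

\subsection{Vanishing cycles}
Let $M$ be a complex manifold, and let $V\subset M$ be the complement of a nowhere dense analytic subset. Let $\LL$ be a local system of lattices on $V$ with a flat alternating form.

We call $\LL$ \textit{nodal} if each $b\in M$ has a connected neighbourhood $W$ with the following property. There are finitely many holomorphic functions $t_e$ on $W$, which vanish at $b$ and are invertible on $W\cap V$, and pairwise orthogonal flat sections $\delta_e$ over $W\cap V$, such that each loop in $W\cap V$ acts by
\begin{equation}\label{eq:PL}
\gamma\mapsto\gamma+\sum_en_e\langle\gamma,\delta_e\rangle\delta_e.
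\end{equation}
Here, $n_e$ is the winding number of $t_e$ along the loop.

For a connected open subset $W'$ of such a neighbourhood, take the quotient of a fibre of $\LL$ by its $\pi_1(W'\cap V)$-invariants. Monodromy acts trivially on this quotient, so it does not depend on the base point. These quotients form a presheaf on a basis of $M$, and we denote the associated sheaf by $q(\LL)$. It is functorial for all morphisms between nodal local systems, whether or not they respect the forms.

There is a loop for which all $n_e$ are positive, namely the boundary of a small general disc through $b$. If $\gamma$ is invariant, then pairing \eqref{eq:PL} with $\gamma$ gives $\sum n_e\langle\gamma,\delta_e\rangle^2=0$. Thus the invariants are the classes orthogonal to all $\delta_e$, and
\begin{equation}\label{eq:stalk}
q(\LL)_b=\text{the image of the map }\gamma\mapsto(\langle\gamma,\delta_e\rangle)_e.
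\end{equation}
For a generically smooth family of nodal curves, the Picard--Lefschetz formula shows that the first homology is nodal, for a suitable sign of the form. In this case, \eqref{eq:stalk} identifies $q(\LL)$ with $H_1(\Gamma,\Z)$.

For a sublattice $U\subset\Z^S$, we define a sheaf of lattices $H_U$ on $Q$ by
$$H_U(I)=U/(U\cap\Z^I)\subset\Z^{S\setminus I}.$$

\begin{theorem}\label{thm:obstruction}
Let $\VV$ be a local system of lattices on $B^*$ with a flat alternating form. Suppose that its monodromy on $\Delta\cap B^*$ is given by \eqref{eq:PL}, for the functions $t_s$ and pairwise orthogonal classes $\delta_s$. Let $U\subset\Z^S$ be the image of $\gamma\mapsto(\langle\gamma,\delta_s\rangle)_s$. If $\VV$ factors through curves with an exponent $m$ prime to $\ell$, then $\kappa(H_U)=0$ in $D^b(Q)$.
\end{theorem}
\begin{proof}
Let $\cC_i\to V'$ be as in Definition \ref{def:factor}. We may discard the curves of genus $0$, and after a further base change each family has a section. The moduli stack of stable pointed curves is proper. Hence, after shrinking and covering $V'$, we may assume that $V'$ is a dense open subset of an alteration $\tilde B$ over which each $\cC_i$ extends to a stable pointed curve, see \cite{Del85}. Let $\Gamma_i$ be its sheaf of dual graphs, and write $H_i=H_1(\Gamma_i,\Z)|_{\tilde\Delta}$.

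The pullback of $\VV$ is nodal on $\tilde\Delta$. At a point $b$, the relevant functions are those $t_s\circ h$ which vanish at $b$. By \eqref{eq:stalk}, the sheaves $q(h^*\VV)$ and $\tilde p^*H_U$ are the same quotient of the constant sheaf $U$. Applying $q$ to the factorisation, we obtain morphisms
$$\tilde p^*H_U\to\bigoplus_iH_i\to\tilde p^*H_U$$
with composition $m$. Together with the sections of Lemma \ref{lem:graph}, they give
$$(\tilde p^*H_U)_\Lambda[1]\to\bigoplus_i(H_i)_\Lambda[1]\to\bigoplus_i\Ch(H_i)\to\Ch(\tilde p^*H_U).$$
The composition of this morphism with $\pi$ is $m$, which is invertible in $\Lambda$. Therefore $\tilde p^*\kappa(H_U)=0$, and the result follows from Proposition \ref{prop:alteration}.
\end{proof}

\section{The Kummer configuration}\label{sec:kummer}
The goal of this section is Theorem \ref{thm:kummer}, which shows that the obstruction class of one particular lattice is non-zero. From now on, $\Lambda=\FF_3$.

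\subsection{Nodes and tropes}
Let $\hat S$ and $\hat T$ be the sets of vectors in $\{\pm1\}^6$ whose entries have product $1$ and $-1$, respectively. Let $S=\hat S/\pm1$ and $T=\hat T/\pm1$. Both sets have sixteen elements, and they play the roles of the nodes and the tropes of a Kummer surface.

We choose a representative $g_s$ for each $s\in S$, and likewise a representative for each $\tau\in T$. This identifies $\Lambda^S$ and $\Lambda^T$ with the odd functions on $\hat S$ and $\hat T$. We view $\tau$ as the linear form $\sum\tau_iv_i$. Then $\tau(g_s)\in\{0,\pm4\}$, and we write
$$I_\tau=\{s\in S\mid\tau(g_s)=0\}.$$
We multiply sign vectors componentwise. Note that a product of two or of four distinct coordinates has sum zero over $\hat S$, and also over $\hat T$.

The lattice of interest is
\begin{equation}\label{eq:U}
U=\Big\{u\in\Z^S\ \Big|\ \sum u_sg_s=0\Big\}.
\end{equation}

\begin{lemma}\label{lem:minors}
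We have $U_\Lambda=\ker(\Lambda^S\to\Lambda^6)$, and $H_U(I)_\Lambda=U_\Lambda/(U_\Lambda\cap\Lambda^I)$ for all $I\subset S$.
\end{lemma}
\begin{proof}
Let $A$ be a matrix whose rows are six of the $g_s$. Subtract the first row from the others and divide those five rows by $2$. All row sums are then even, so $64$ divides $\det A$. The principal $2\times2$ minors of $AA^t$ all equal $36-4=32$. Maclaurin's inequality for the eigenvalues of $AA^t$ gives $(\det A)^2\leq32^3<192^2$. Thus $|\det A|\in\{0,64,128\}$.

Hence every basis of $\Q^6$ among the $g_s$ is a basis of $\Z_{(3)}^6$. It follows that the cokernel of $\Z^I\to\Z^6$ has no $3$-torsion for any $I$, so taking its kernel commutes with reduction modulo $3$.
\end{proof}

We write $e_k$ for the elementary symmetric polynomials, and $D_s$ for the derivative in the direction $g_s$ on $\Lambda[v]=\Lambda[v_1,\dots,v_6]$. For $\epsilon\in\hat S$, define
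$$\varphi(\epsilon)=e_3(\epsilon_1v_1,\dots,\epsilon_5v_5).$$
Note that only five variables appear. For distinct $a,b,c$, the function $\epsilon_a\epsilon_b\epsilon_c$ lies in $U_\Lambda$. Hence $\varphi\in U_\Lambda\otimes\Lambda[v]$.

\begin{lemma}\label{lem:derivative}
For each $s\in S$, we can write
$$D_s\varphi=\sum_{\tau\in T}\rho_{s,\tau}\otimes\tau^2,$$
where $\rho_{s,\tau}\in U_\Lambda$ is supported in $I_\tau\setminus\{s\}$.
\end{lemma}
\begin{proof}
For $a\neq b$, we have $\sum_{\tau\in T}\tau_a\tau_b\tau^2=32v_av_b=-v_av_b$. So the formula holds with
$$\rho_{s,\tau}(\epsilon)=-\sum_{j=1}^5(g_s)_j\,\epsilon_j\,e_2\big(\epsilon_a\tau_a\mid a\leq5,\ a\neq j\big).$$
This is a combination of the functions $\epsilon_j\epsilon_a\epsilon_b$, so it lies in $U_\Lambda$.

If $\tau(\epsilon)\neq0$, then five of the six signs $\epsilon_a\tau_a$ agree. Any four of the six then have sum $\pm4$ or $\pm2$, so each $e_2$ in the formula is $6$ or $0$. Thus $\rho_{s,\tau}(\epsilon)=0$. Finally, for $\epsilon=g_s$, the formula gives $-3e_2(\epsilon_1\tau_1,\dots,\epsilon_5\tau_5)=0$.
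\end{proof}

\subsection{Tetrads}
A \textit{matching} is a partition $\mu$ of $\{1,\dots,6\}$ into three pairs. We order each pair and put
$$P_\mu(\sigma)=\prod_{(a,b)\in\mu}(\sigma_a-\sigma_b).$$
The three matchings which contain a given pair satisfy a three-term Pl\"ucker relation. By the classical straightening law, the fifteen polynomials $P_\mu$ span a five-dimensional $\Lambda$-vector space $\cN$, and the Pl\"ucker relations generate all linear relations among them.

In an element of $\cN$, complementary cubic monomials have opposite coefficients. They are also opposite as functions on $\hat T$, and there are no other relations among the squarefree cubic monomials on $\hat T$. Hence $\cN$ embeds in the space of functions on $\hat T$. Its elements are odd, are supported on the twenty vectors with three minus signs, and satisfy $\sum f(\sigma)\sigma=0$. The functions with these three properties form a space of dimension $10-5=5$, which is therefore equal to $\cN$.

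Changing signs on the pairs of a matching $\mu$ divides $S$ into four orbits of size four. We call these the \textit{tetrads} of type $\mu$. For such a tetrad $C$, define a function on $\hat S\times\hat T$ by
$$E_C(\epsilon,\tau)=\mathbf 1_C(\epsilon)P_\mu(\epsilon\tau).$$
Changing the signs of $\epsilon$ on one pair of $\mu$ changes the sign of $P_\mu(\epsilon\tau)$. Hence $E_C=c_C\otimes c'_C$ with $c_C\in\Lambda^S$ and $c_C'\in\Lambda^T$, where
\begin{equation}\label{eq:tetrad}
c_C\in U_\Lambda\cap\Lambda^C,\qquad\sum_{\tau\in T}c'_C(\tau)\tau=0,\qquad C\subset I_\tau\text{ if }c'_C(\tau)\neq0.
\end{equation}

Let $\cM$ be the space of functions $M\colon\hat S\times\hat T\to\Lambda$ which are odd in each variable, vanish whenever $\tau(\epsilon)\neq0$, and satisfy
$$\sum_\epsilon M(\epsilon,\tau)\epsilon=0\text{ for all }\tau,\qquad\sum_\tau M(\epsilon,\tau)\tau=0\text{ for all }\epsilon.$$
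It contains each $E_C$. We call the function $\sigma\mapsto M(g_s,g_s\sigma)$ the \textit{row} of $M$ at $s$. Each row lies in $\cN$.

\begin{lemma}\label{lem:tetrads}
Let $r\neq s$, and suppose that the rows of $M\in\cM$ at $r$ and at $s$ vanish. Then $M$ is a linear combination of those $E_C$ for which $r,s\notin C$.
\end{lemma}
\begin{proof}
We first show that the $E_C$ span $\cM$. The $2$-group $\hat S/\pm1$ acts on $\cM$ by multiplying both variables, so $\cM$ is spanned by eigenvectors. An eigenvector has the form $\chi(\epsilon)f(\epsilon\tau)$, with $f\in\cN$ and with $\chi=1$ or $\chi=\epsilon_a\epsilon_b$. The case $\chi=1$ is clear, since $P_\mu(\epsilon\tau)$ is the sum of the four $E_C$ of type $\mu$.

By symmetry, it remains to treat $\chi=\epsilon_1\epsilon_2$. The condition $\sum_\epsilon M(\epsilon,\tau)\epsilon=0$ then implies that the coefficient of $\sigma_1\sigma_2$ in $f$, which is a linear form in $\sigma_3,\dots,\sigma_6$, vanishes. Every difference $\sigma_c-\sigma_d$ of these variables occurs, up to sign, as this coefficient for some $P_\mu$. So the possible $f$ form a space of dimension at most $5-3=2$. This space is therefore spanned by the $P_\mu$ with $\{1,2\}\in\mu$. For these matchings, $\chi$ is constant on each tetrad, and $\chi(\epsilon)P_\mu(\epsilon\tau)$ is a signed sum of four $E_C$.

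Now write $M=\sum w_CE_C$. For a pair $\{a,b\}$, the set
$$F_{ab}(r)=\{\epsilon\mid\epsilon_a\epsilon_b=(g_r)_a(g_r)_b\}$$
is a union of two tetrads of type $\mu$ for each $\mu$ containing $\{a,b\}$. Multiply the Pl\"ucker relation of $\{a,b\}$, evaluated at $\epsilon\tau$, by the indicator function of $F_{ab}(r)$. We obtain a relation among six $E_C$ with $C\subset F_{ab}(r)$, whose row at $r$ is that Pl\"ucker relation. The vanishing of the row of $M$ at $r$ says that the $w_C$ with $r\in C$ form a relation among the $P_\mu$. Subtracting six-term relations, we may thus assume that $w_C=0$ whenever $r\in C$.

After renumbering, $\pm g_s$ is obtained from $g_r$ by changing the signs at $1$ and $2$. The tetrad of type $\mu$ through $s$ contains $r$ if and only if $\{1,2\}\in\mu$. So the $w_C$ with $s\in C$ form a relation among the twelve $P_\mu$ with $\{1,2\}\notin\mu$. By the Pl\"ucker relations these twelve still span $\cN$, so their space of relations has dimension $7$.

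Consider the eight Pl\"ucker relations of the pairs $\{1,b\}$ and $\{2,b\}$ with $b\geq3$. Each of the twelve matchings occurs in exactly two of them. The resulting graph is $K_{4,4}$ with a perfect matching removed, which is connected. Hence any seven of the eight relations are independent, and they span the space of relations. The sets $F_{1b}(s)$ and $F_{2b}(s)$ do not contain $r$. Subtracting the corresponding six-term relations therefore removes all tetrads through $s$, without introducing any through $r$.
\end{proof}

\subsection{Evaluating the obstruction}

\begin{theorem}\label{thm:kummer}
For $\ell=3$ and the lattice $U$ of \eqref{eq:U}, we have $\kappa(H_U)\neq0$.
\end{theorem}
\begin{proof}
Divide $\R^{S\setminus I}$ into unit cubes, and let $K(I)$ be the cellular chain complex of $\R^{S\setminus I}/H_U(I)$ with coefficients in $\Lambda$. The coordinate projections make $K$ a complex of sheaves on $Q$, and $K\simeq\Ch(H_U)$ by \eqref{eq:classifying}.

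Choose a projective resolution $(R_\bullet,\partial)$ of $(H_U)_\Lambda$ in which $R_0$ is the constant sheaf $U_\Lambda$. Concretely, $R_k$ is a vector space with a basis labelled by subsets of $S$, and $R_k(I)$ is spanned by the basis vectors whose label is contained in $I$. By Lemma \ref{lem:minors}, the sequence
\begin{equation}\label{eq:resolution}
R_3(I)\to R_2(I)\to R_1(I)\to U_\Lambda\cap\Lambda^I\to0
\end{equation}
is exact for every $I$.

Suppose that $\kappa(H_U)=0$. Then there is a chain map of sheaves $\Phi\colon R_\bullet\to K_{\bullet+1}$ such that $\Phi(u)$ is a $1$-cycle of class $u$ for every $u\in R_0=U_\Lambda$. We derive a contradiction by evaluating cochains on $\Phi$.

\textit{Cochains.} For $f\in\Lambda[v]$ and distinct $s_1,\dots,s_k\in S$, we define a cochain $f\,dx_{s_1}\cdots dx_{s_k}$. On the oriented cube with centre $x$ and directions $s_1,\dots,s_k$, it takes the value $f(\sum x_sg_s)$. On cubes with other directions it vanishes. This makes sense because $x$ has half-integral coordinates and $2$ is invertible in $\Lambda$.

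If no $s_i$ lies in $I$, and $f$ is invariant under translation by $g_s$ for all $s\in I$, then this cochain descends to $K(I)$. We call sums of such cochains \textit{$I$-admissible}. The coboundary is
$$d(f\,dx_{s_1}\cdots dx_{s_k})=\sum_{s\in S}\big(f(v+g_s/2)-f(v-g_s/2)\big)\,dx_s\,dx_{s_1}\cdots dx_{s_k}.$$
The difference in brackets is $D_sf$ if $\deg f\leq2$. If $f$ is a cubic form, it is $D_sf+f(g_s)/4=D_sf+f(g_s)$.

For $a\in R_k(I)$ and an $I$-admissible $(k+1)$-cochain $\omega$, put $\langle a,\omega\rangle=\omega(\Phi(a))$. As $\Phi$ is a morphism of sheaves, this does not depend on $I$. For $a\in R_k(I)$ with $k\geq1$, an $I$-admissible $k$-cochain $\omega$, and $u\in R_0$, we have
\begin{equation}\label{eq:stokes}
\langle\partial a,\omega\rangle=\langle a,d\omega\rangle,\qquad\langle u,df\rangle=0,\qquad\langle u,dx_s\rangle=u_s.
\end{equation}

\textit{Step 1.} Write $\varphi=\sum u_i\otimes f_i$ with cubic forms $f_i$, and expand the identity $\sum\langle u_i,df_i\rangle=0$. For each $s$, the constant terms contribute the value of the polynomial $\varphi(g_s)$ at $v=g_s$, which is $e_3(1,1,1,1,1)=10$. By Lemma \ref{lem:derivative}, we obtain
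\begin{equation}\label{eq:A}
16\cdot10+A=0,\qquad\text{where }A=\sum_{s,\tau}\langle\rho_{s,\tau},\tau^2dx_s\rangle.
\end{equation}
Since $160\neq0$ in $\Lambda$, it suffices to prove that $A=0$.

\textit{Step 2.} By \eqref{eq:resolution}, there is $a_{s,\tau}\in R_1(I_\tau\setminus\{s\})$ with $\partial a_{s,\tau}=\rho_{s,\tau}$. The cochain $\tau^2dx_s$ is admissible for $I_\tau\setminus\{s\}$. Fix a total order on $S$. Then \eqref{eq:stokes} gives
$$A=2\sum_{r<s}\sum_\tau\langle b_{rs,\tau},\tau\,dx_rdx_s\rangle,\qquad b_{rs,\tau}=\tau(g_r)a_{s,\tau}-\tau(g_s)a_{r,\tau}.$$
Since $\tau(g_r)\neq0$ implies $r\notin I_\tau$, we have $b_{rs,\tau}\in R_1(I_\tau\setminus\{r,s\})$.

\textit{Step 3.} Fix $r<s$, and define $M(-,\tau)=\partial b_{rs,\tau}\in U_\Lambda$. We have
$$2\sum_\tau\partial b_{rs,\tau}\otimes\tau=D_rD_s\varphi-D_sD_r\varphi=0.$$
So $M\in\cM$, and its rows at $r$ and $s$ vanish. By Lemma \ref{lem:tetrads}, we can write $M=\sum_Cw_{rs,C}\,c_C\otimes c'_C$, where $C$ runs over tetrads containing neither $r$ nor $s$.

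For each tetrad, choose $a_C\in R_1(C)$ with $\partial a_C=c_C$. By \eqref{eq:tetrad} and \eqref{eq:resolution}, there are $y_{rs,\tau}\in R_2(I_\tau\setminus\{r,s\})$ with
\begin{equation}\label{eq:y}
\partial y_{rs,\tau}=b_{rs,\tau}-\sum_Cw_{rs,C}\,c'_C(\tau)\,a_C.
\end{equation}
Moreover, \eqref{eq:tetrad} shows that $\sum_\tau\langle a_C,c'_C(\tau)\tau\,dx_rdx_s\rangle=0$, each cochain in this sum being $C$-admissible. We may therefore replace $b_{rs,\tau}$ by $\partial y_{rs,\tau}$ in the formula for $A$. Applying \eqref{eq:stokes} again gives
$$A=2\sum_{q<r<s}\langle z_{qrs},dx_qdx_rdx_s\rangle,$$
where
$$z_{qrs}=\sum_\tau\big(\tau(g_q)y_{rs,\tau}-\tau(g_r)y_{qs,\tau}+\tau(g_s)y_{qr,\tau}\big)\in R_2(S\setminus\{q,r,s\}).$$

\textit{Step 4.} We compute $\partial z_{qrs}$ from \eqref{eq:y}. The terms involving the $b$'s cancel for each $\tau$, by their definition. The terms involving $a_C$ vanish, because $\sum_\tau c'_C(\tau)\tau=0$. Thus $\partial z_{qrs}=0$, and $z_{qrs}=\partial z'$ for some $z'\in R_3(S\setminus\{q,r,s\})$. The cochain $dx_qdx_rdx_s$ is closed, and it is admissible for $S\setminus\{q,r,s\}$. So it pairs to zero with $z_{qrs}$. Hence $A=0$, contradicting \eqref{eq:A}.
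\end{proof}

\section{Fano threefolds}

\subsection{Quartic double solids}
We recall a classical construction, see \cite{Hud05,Pro13}. Let $Y$ be the blow-up of $\PP^3$ in six general points, with hyperplane class $L$ and exceptional divisors $E_1,\dots,E_6$. The system $|2L-\sum E_i|$ defines a morphism $Y\to\PP^3$ of degree $2$. Its Stein factorisation is a double solid $X_0$, branched along a Kummer quartic $\{F_0=0\}$. The morphism $Y\to X_0$ is a small resolution of the sixteen nodes. Its exceptional curves are the strict transforms $C_{ij}$ of the fifteen lines through two of the points, and the strict transform $C_0$ of the twisted cubic through all six.

\begin{lemma}\label{lem:independent}
The sixteen nodes impose independent conditions on quartic forms.
\end{lemma}
\begin{proof}
A partition of the six points into two triples gives a pair of planes in $|2L-\sum E_i|$, hence a plane in the target $\PP^3$. This plane contains the image of $C_{ij}$ if $i$ and $j$ lie in the same triple, and it does not contain the image of $C_0$. Every pair lies in a triple of one of the partitions
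$$123|456,\qquad145|236,\qquad126|345,\qquad136|245.$$
This gives a quartic through exactly fifteen of the nodes. The projective automorphisms of a Kummer quartic act transitively on its nodes, and the result follows.
\end{proof}

Let $B$ be an \'etale neighbourhood of $F_0$ in the affine space of quartic forms. We choose it so that, in an affine chart around each node $s$, the critical point $s$ of $F_0$ extends to a critical point of $F$ depending regularly on $F\in B$. Let $t_s$ be the corresponding critical value. Its differential at $F_0$ is evaluation at $s$, so the $dt_s$ are independent by Lemma \ref{lem:independent}. After shrinking $B$, the double solid $X_b$ is smooth for all $b\in B^*$.

Let $\VV$ be the local system of the groups $H_3(X_b,\Z)$ on $B^*$. The sixteen vanishing spheres $\delta_s$ are disjoint. By the Picard--Lefschetz formula, the monodromy of $\VV$ near $F_0$ is given by \eqref{eq:PL}, for a suitable sign of the intersection form.

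\begin{lemma}\label{lem:lattice}
For suitable orientations of the $\delta_s$, the image of the map $H_3(X_b,\Z)\to\Z^{16}$, $\gamma\mapsto(\langle\gamma,\delta_s\rangle)_s$, is the lattice $U$ of \eqref{eq:U}.
\end{lemma}
\begin{proof}
Let $W\subset X_b$ be the complement of tubular neighbourhoods of the vanishing spheres. It is also the complement in $Y$ of tubular neighbourhoods of the exceptional curves. These have real codimension $4$, so $H_2(W,\Z)=H_2(Y,\Z)$. The sequence of the pair $(X_b,W)$ reads
$$H_3(X_b,\Z)\to\Z^{16}\to H_2(Y,\Z).$$
The first map is the one in the statement. For suitable orientations, the second sends the basis vectors to the classes of the exceptional curves. So the image consists of the linear relations among these classes.

The exceptional curves are orthogonal to $2L-\sum E_i$, so their classes are determined by the vectors $m=(E_i\cdot C)_i\in\Z^6$. The linear map
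$$m\mapsto2m-\tfrac12\Big(\sum m_i\Big)(1,\dots,1)$$
is injective. It sends $C_0$ to $(-1,\dots,-1)$, and $C_{ij}$ to the sign vector which is positive exactly at $i$ and $j$. These vectors represent the sixteen elements of $S$.
\end{proof}

\begin{lemma}\label{lem:unirational}
A smooth quartic double solid $X$ admits a dominant rational map $\PP^3\dashrightarrow X$ of degree $6$.
\end{lemma}
\begin{proof}
This is classical. Choose a bitangent line of the branch surface. The pencil of planes through it makes $X$ birational to a del Pezzo surface of degree $2$ over $\CC(t)$. Each component of the preimage of the line is a $(-1)$-curve defined over $\CC(t)$. Contracting one of them gives a smooth cubic surface with a rational point lying on none of its lines. Such a surface has a unirational parametrisation of degree $6$ by \cite[Theorem 29.4]{Man86}.
\end{proof}

\begin{theorem}\label{thm:qds}
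Let $X$ be a very general quartic double solid, with intermediate Jacobian $(J,\theta)$. Then $\Tor(X)=6$. Moreover, if $m\cdot\theta^9/9!$ is algebraic, then $3$ divides $m$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:lattice} and Theorems \ref{thm:obstruction} and \ref{thm:kummer}, the local system $\VV$ does not factor through curves with any exponent prime to $3$. Lemma \ref{lem:factor} now gives the statement about $J$, which has dimension $10$. It also shows that $3$ divides $\Tor(X)$.

The torsion order is even by \cite{Voi15}: one applies Theorem \ref{thm:specialisation} to the Artin--Mumford double solid, whose resolution has a Brauer class of order $2$. Finally, $\Tor(X)$ divides $6$ by Lemma \ref{lem:unirational}.
\end{proof}

\subsection{Gushel--Mukai threefolds}
The smooth prime Fano threefolds of genus $6$ form an irreducible family, see \cite{DK18}. Its general member is
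$$X=\Gr(2,V_5)\cap\{\omega_1=\omega_2=0\}\cap\{q=0\}\subset\PP(\wedge^2V_5).$$
Here, $V_5$ is a five-dimensional vector space, $\omega_1$ and $\omega_2$ are general alternating forms on $V_5$, and $q$ is a general quadratic form on $\wedge^2V_5$. The next lemma is a variant of Roitman's argument with tangent lines, see \cite{CL17}.

\begin{lemma}\label{lem:gmupper}
For $X$ as above, $\Tor(X)$ divides $6$.
\end{lemma}
\begin{proof}
For $v\in\PP(V_5)$, let $L_v$ be the linear space of two-dimensional subspaces which contain $v$ and are isotropic for $\omega_1$ and $\omega_2$. It is a line, unless $v$ lies on the curve of kernels of the pencil $\langle\omega_1,\omega_2\rangle$, in which case it is a plane.

Let $\Omega\subset\PP(V_5)$ be the open set where $L_v$ is a line not contained in $X$. The schemes $Z_v=L_v\cap X$ form a finite flat family of degree $2$ over $\Omega$. Its closure is a correspondence from $\PP^4$ to $X$. Hence
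\begin{equation}\label{eq:constant}
[Z_v]=2x_0\in\CH_0(X_k)
\end{equation}
for every field $k\supset\CC$ and every $v\in\Omega(k)$.

The threefold $X$ contains no plane and is not covered by lines. So the sets $L_v\cap X$ with $v\notin\Omega$ do not cover $X$. If $W$ is the two-dimensional subspace corresponding to the generic point $\eta$, it follows that $\PP(W)\subset\Omega$.

For $v\in\PP(W)$, the scheme $Z_v$ contains $\eta$. It is a double point exactly when the three linear forms
$$\omega_1(v,-),\qquad\omega_2(v,-),\qquad q(\eta,v\wedge-)$$
on $V_5/W$ are dependent, where $q$ also denotes the polar form. This is a cubic equation in $v\in\PP(W)$, so it has a solution over an extension $k/\CC(X)$ of degree $1$ or $3$. By \eqref{eq:constant}, we have $2(\eta-x_0)=0$ over $k$. Pushing forward gives $6(\eta-x_0)=0$.
\end{proof}

The two families of threefolds are related as follows.

\begin{proposition}\cite[\S2]{KS25}\label{prop:bridge}
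The blow-up of a general quartic double solid along a general line is a small resolution of a nodal Fano threefold. The latter is a flat projective degeneration of smooth prime Fano threefolds of genus $6$.
\end{proposition}

\begin{theorem}\label{thm:gm}
A very general Gushel--Mukai threefold $X$ has $\Tor(X)=6$.
\end{theorem}
\begin{proof}
Apply Proposition \ref{prop:bridge} to a very general quartic double solid. The blow-up has torsion order $6$ by Theorem \ref{thm:qds}, so $6$ divides $\Tor(X)$ by Theorem \ref{thm:specialisation}. The converse is Lemma \ref{lem:gmupper}.
\end{proof}

\subsection{Parametrisations and quadric bundles}

\begin{corollary}\label{cor:applications}
Let $X$ be a very general quartic double solid or Gushel--Mukai threefold.
\begin{itemize}
\item[i)] Every dominant rational map $\PP^3\dashrightarrow X$ has degree divisible by $6$. For the quartic double solid, the least degree is $6$.
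\item[ii)] $X$ is not stably birational to a quadric bundle of positive relative dimension over a rational variety.
\end{itemize}
\end{corollary}
\begin{proof}
Part i) follows from Theorems \ref{thm:qds} and \ref{thm:gm} and Lemma \ref{lem:unirational}.

For ii), let $Y\to\PP^d$ be a morphism from a smooth projective variety, whose generic fibre $Z$ is a smooth quadric of positive dimension over $k=\CC(\PP^d)$. It suffices to show that $\Tor(Y)$ divides $2$. Let $z$ be a zero-cycle of degree $2$ on $Z$. Over $\CC(Y)$, the quadric has the point $\eta$ and is therefore rational, so $2\eta$ is rationally equivalent to $z$. As $k$ is purely transcendental over $\CC$, we have $\CH_0(Y_k)=\CH_0(Y)=\Z$. Hence $z=2x_0$ on $Y_k$, and $2(\eta-x_0)=0$.
\end{proof}

Part ii) includes the smooth cubic hypersurfaces of dimension at least two, since projection from a line makes them birational to conic bundles over projective space.

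\end{document}
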